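\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ob}{\overline{\omega}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{From the Gross--Pitaevskii Field to the Collisionless Two-Fluid Model:\\
Kinetics without a Closure Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-fluid description of a superfluid can be obtained formally from one classical field, by placing random waves of amplitude $\epsilon$ on a background that varies on the scale $1/\delta$. In the collisionless range $\epsilon^2\ll\delta\ll\epsilon$, the waves should obey a Vlasov equation and act back on the background as a normal fluid. Energy estimates do not reach this range, because the background evolves over many nonlinear times $1/\epsilon$. We prove the prediction for the untruncated Gross--Pitaevskii equation with Gaussian initial excitations in dimensions $d=2,3$. On an arbitrary smooth background flow it holds for $\delta\ll\epsilon\le\delta^{1/2+d/8+\kappa}$, with any $\kappa>0$. On a uniform condensate it holds for $\delta\ll\epsilon\le\delta^{1/2+\kappa}$, which is the whole collisionless range up to an arbitrarily small power. No vortices form, the waveaction follows the Vlasov equation, and the mass flux and chemical potential acquire their two-fluid corrections. For a uniform system we also derive the three-wave collision integral up to an arbitrarily small power of the kinetic time. The proof combines a bilinear estimate for refracted Bogoliubov waves with an operator-norm bound on Feynman diagrams.
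\end{abstract}

\section{Introduction}

Since the work of Landau \cite{landau}, the normal component of a superfluid has been understood as a gas of excitations moving through a background fluid. In the kinetic form of this picture, described by Khalatnikov \cite{khal}, the background refracts the excitations, while the excitations carry mass and shift the chemical potential. Putterman and Roberts \cite{PR} argued that this entire structure is contained in a single nonlinear classical field.

Salman, Berloff and Roberts \cite{SBR} (hereafter SBR) presented the argument for the Gross--Pitaevskii (GP) equation. It involves a wave amplitude $\epsilon$ and a scale ratio $\delta$. For $\epsilon^2\ll\delta\ll\epsilon$ they obtain a Vlasov equation for the waveaction. A quasi-Gaussian closure supplies collision terms like those of Zaremba, Nikuni and Griffin \cite{ZNG}, and averaging at order $\epsilon^2$ gives the two-fluid equations for the mass and the superfluid velocity. Related derivations were given by Lvov, Nazarenko and West \cite{LNW} and by Ruiz, Glinsky and Dodin \cite{RGD}. None of these derivations estimates the discarded terms.

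Rigorous results have come from two directions. Grenier \cite{grenier} justified the Euler limit without excitations, and B\'ethuel, Danchin and Smets \cite{BDS} treated small long waves on a constant state. Weakly nonlinear geometric optics (e.g.\ \cite{JMR}) concerns amplitudes $\epsilon\sim\delta$, since its stability bound is $\exp(C\epsilon/\delta)$. In wave turbulence, on the other hand, randomness has been used to reach much longer times. Following Lukkarinen and Spohn \cite{LS}, Buckmaster {\em et al.} \cite{BGHS}, and Collot and Germain \cite{CG}, Deng and Hani \cite{DH} derived the four-wave kinetic equation in the absence of a condensate. Chen and Hott \cite{CH} studied the onset of collisions near a condensate in the quantum many-body problem. The work closest to ours is that of Ampatzoglou, Collot and Germain \cite{ACG}. They derived an inhomogeneous three-wave equation, up to a small power of the kinetic time, for a semilinear model with constant coefficients and quadratic dispersion. We know of no earlier result for random nonlinear waves with $\epsilon\gg\delta$ that includes refraction by a background flow or the reaction of the waves on that flow.

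Our aim is to prove both effects for the GP equation itself. As in \cite{CG,ACG}, we construct an expansion to high order and control the equation linearised about it. The diagrams must be estimated differently, because refraction destroys conservation of wavenumber along their lines. We prove a bilinear estimate for refracted waves, of the kind introduced by Klainerman and Machedon \cite{KM} for free Schr\"odinger waves. It bounds a single vertex in the tensor norms used by Deng, Nahmod and Yue \cite{DNY}. Whole diagrams are then bounded by adapting an idea of Mingo and Speicher \cite{MS} from random matrix theory.

\section{Random Excitations of a Classical Field}

We set $\hbar=m=g=1$, take $d\in\{2,3\}$, and consider
\begin{equation}
i\psi_t=-\tfrac12\Delta\psi+|\psi|^2\psi,\qquad x\in\mathbb T_\delta=(\mathbb R/2\pi\delta^{-1}\mathbb Z)^d. \label{GP}
\end{equation}
Where $\psi=\rho^{1/2}e^{i\varphi}$ does not vanish, this is equivalent to
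\begin{equation}
\rho_t+\nabla\cdot(\rho\nabla\varphi)=0,\qquad
\varphi_t+\tfrac12|\nabla\varphi|^2+\rho=Q(\rho):=\frac{\Delta\rho}{4\rho}-\frac{|\nabla\rho|^2}{8\rho^2}. \label{mad}
\end{equation}
The slow variables are $\tau=\delta t$ and $X=\delta x\in\mathbb T^d$. The background is any smooth periodic solution, with $\rho_0>0$, of
\[
\partial_\tau\rho_0+\nabla_X\cdot(\rho_0v_0)=0,\qquad
\partial_\tau\varphi_0+\tfrac12|v_0|^2+\rho_0=0,\qquad v_0=\nabla_X\varphi_0,
\]
on a neighbourhood of $[0,\tau_*]$. We do not assume that $\tau_*$ is small, and rays may form caustics. The background is called {\em uniform} if $\rho_0$ is constant and $v_0=0$. We write
\[
\rho=\rho_0+r,\qquad \varphi=\varphi_0/\delta+\theta,\qquad z=(r,\theta).
\]

The excitations have wavelengths comparable to the healing length, so we keep the full Bogoliubov dispersion law. The frequency and the right and left polarisation vectors are
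\begin{gather*}
\omega=k\cdot v_0+\ob,\qquad \ob=|k|\big(\rho_0+\tfrac14|k|^2\big)^{1/2},\qquad \gamma=(\rho_0|k|^2/\ob)^{1/2},\\
\mathbf e=2^{-1/2}(\gamma,-i/\gamma)^{T},\qquad \mathbf l=2^{-1/2}(1/\gamma,\,i\gamma).
\end{gather*}
Thus $\mathbf l\mathbf e=1$ and $\mathbf l\bar{\mathbf e}=0$. Let $\mathcal S=C_c^\infty(\mathbb T^d\times(\mathbb R^d\setminus0))$, fix $b\in\mathcal S$, and let $g_k$ be independent standard complex Gaussians. The initial state is $z(0)=\epsilon z_1(0)$, where
\begin{equation}
z_1(0,x)=2\,\mathrm{Re}\,\Big(\frac{\delta}{2\pi}\Big)^{d/2}\sum_{k\in\delta\mathbb Z^d}g_k\,b(X,k)\,\mathbf e(0,X,k)\,e^{ik\cdot x}. \label{data}
\end{equation}
Nothing is assumed about the statistics at later times. We define $\Op(c)e^{ik\cdot x}=c(X,k)e^{ik\cdot x}$ and measure the waveaction against $f\in\mathcal S$ by
\[
\mathcal N_f(z)=\delta^d\big\langle\Op(f\,\mathbf l^*\mathbf l)z,z\big\rangle_{L^2(\mathbb T_\delta)}.
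\]

The limiting waveaction is the solution of the Vlasov equation
\begin{equation}
\partial_\tau n+\nabla_k\omega\cdot\nabla_Xn-\nabla_X\omega\cdot\nabla_kn=0,\qquad n(0)=|b|^2. \label{vlasov}
\end{equation}
It remains in $\mathcal S$, since $|\nabla_X\omega|\le C|k|$. Its moments
\[
\mathbf j_n=\int k\,n\,\frac{dk}{(2\pi)^d},\qquad \mu_n=\int\frac{\partial\ob}{\partial\rho_0}\,n\,\frac{dk}{(2\pi)^d}
\]
drive a correction $(\rho_2,\varphi_2)$ to the background. This correction vanishes at $\tau=0$ and, with $v_2=\nabla_X\varphi_2$, solves
\begin{equation}
\partial_\tau\rho_2+\nabla_X\cdot(\rho_2v_0+\rho_0v_2+\mathbf j_n)=0,\qquad
\partial_\tau\varphi_2+v_0\cdot v_2+\rho_2+\mu_n=0. \label{mean}
\end{equation}
These are the two-fluid equations for the density $\rho_0+\epsilon^2\rho_2$ and the superfluid velocity $v_s=v_0+\epsilon^2v_2$, taken at order $\epsilon^2$, with $\rho_n(v_n-v_s)=\epsilon^2\mathbf j_n$. For long waves, $\mu_n$ reduces to the term $(E_n/c_0)\,dc_0/d\rho_0$ of SBR.

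\begin{theorem}\label{T1}
Let $\kappa>0$, let $\epsilon/\delta\to\infty$ as $\delta\to0$, and assume either
\begin{itemize}
\item[(i)] $\epsilon\le\delta^{1/2+d/8+\kappa}$, or
\item[(ii)] the background is uniform and $\epsilon\le\delta^{1/2+\kappa}$.
\end{itemize}
For every $M$ and all small $\delta$, with probability at least $1-\delta^M$, the solution of Eqs.\ (\ref{GP}), (\ref{data}) is smooth and has no zero for $0\le t\le\tau_*/\delta$. For each $\tau\in[0,\tau_*]$ and $f\in\mathcal S$, at the time $t=\tau/\delta$,
\begin{gather}
\epsilon^{-2}\mathcal N_f(z)\to(2\pi)^{-d}\iint f\,n\,dX\,dk, \label{lim1}\\
\epsilon^{-2}(r,\delta\theta)\to(\rho_2,\varphi_2),\qquad
\epsilon^{-2}\big(\mathrm{Im}\,\bar\psi\nabla\psi-\rho_0v_0\big)\to\rho_2v_0+\rho_0v_2+\mathbf j_n. \label{lim2}
\end{gather}
The limits hold in probability, those in Eq.\ (\ref{lim2}) after integration against any smooth function of $X$.
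\end{theorem}

To describe collisions we suppress the dependence on $X$, as SBR do. Put $k_3=k_1+k_2$, and let a subscript on $n,f,\gamma,\ob$ denote evaluation at the corresponding wavenumber. Define
\begin{gather*}
V=\frac1{2^{3/2}}\left[\frac{\gamma_3^2\,k_1\cdot k_2+\gamma_1^2\,k_2\cdot k_3+\gamma_2^2\,k_1\cdot k_3}{\gamma_1\gamma_2\gamma_3}
-\frac{\gamma_1\gamma_2\gamma_3}{8\rho_0^2}\sum_{i=1}^3|k_i|^2\right],\\
\Xi=V^2(f_3-f_1-f_2)(n_1n_2-n_3n_1-n_3n_2).
\end{gather*}

\begin{theorem}\label{T2}
Let the background be uniform, let $b$ and $f$ depend only on $k$, and put $n=|b|^2$. Suppose that $t\to\infty$, $\delta t\to0$ and $\delta^{1/\kappa}\le\epsilon\le\delta^\kappa t^{-1/2}$ for some $\kappa>0$. For every $M$ and all small $\delta$ there is an event $\mathcal G$ of probability at least $1-\delta^M$, on which $\psi$ has no zero up to time $t$, such that
\[
\epsilon^{-2}\,\E\big[1_{\mathcal G}\,\mathcal N_f(z(t))\big]=\int fn\,dk
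+\frac{\pi\epsilon^2t}{(2\pi)^d}\iint\Xi\,\delta_{\rm D}(\ob_3-\ob_1-\ob_2)\,dk_1dk_2+o(\epsilon^2t),
\]
where $\delta_{\rm D}$ is the Dirac distribution.
\end{theorem}

Both theorems follow from estimates on an interval $[0,T]$ with $1\le T\le\tau_*/\delta$. In case (i) we take $T=\tau_*/\delta$ and $q=\delta^{-d/8}$. For a uniform background we take $q=1$. In each situation
\begin{equation}
\epsilon\lambda\lesssim\delta^\kappa,\qquad\text{where }\lambda=qT^{1/2}. \label{small}
\end{equation}
Constants in $\lesssim$ are independent of $\delta$ and $\epsilon$. A function is {\em slow} if all its $X$-derivatives are bounded uniformly in $\delta$. A quantity is {\em negligible} if it is $\mathcal O(\delta^M)$ for every $M$. Sobolev norms refer to the variable $x$.

\section{Wave Interactions on a Slowly Varying Background}

Equations (\ref{mad}) become $\partial_tz=Az+F_0+F(z)$, where
\begin{align*}
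Az&=\big(-\nabla\cdot(v_0r+\rho_0\nabla\theta),\;-v_0\cdot\nabla\theta-r+Q'(\rho_0)r\big),\qquad F_0=(0,Q(\rho_0)),\\
F(z)&=\big(-\nabla\cdot(r\nabla\theta),\;-\tfrac12|\nabla\theta|^2+Q(\rho_0+r)-Q(\rho_0)-Q'(\rho_0)r\big).
\end{align*}
Here $\delta^{-2}F_0$ is slow, and $Q'(\rho_0)r=\frac14\nabla\cdot(\rho_0^{-1}\nabla r)+\delta^2cr$ with $c$ slow. We have $A=\mathsf JH$, with $H$ symmetric and $\mathsf J=\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$. The linear propagator $U(t,t')$ therefore preserves
\[
\sigma(z',z)=\int(\theta'r-r'\theta)\,dx.
\]
We write $U(t)=U(t,0)$.

Put $\w(z)=(r,\nabla r,\Delta r,\nabla\theta)$, and let $w,w_i$ denote scalar components of $\w$. Expand $F=\sum_{m\ge2}F_m(z,\dots,z)$ in symmetric multilinear terms. After one integration by parts, $\sigma(\zeta_0,F_m(\zeta_1,\dots,\zeta_m))$ is a finite sum of terms
\begin{equation}
\int c\,w_0(\zeta_0)\,w_1(\zeta_1)\cdots w_m(\zeta_m)\,dx,\qquad c\text{ slow}. \label{vertex}
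\end{equation}
The phase never appears without a gradient. This consequence of gauge invariance is what controls long waves below.

Let $[k]=(\delta^2+|k|^2)^{1/2}$, $\langle k\rangle=(1+|k|^2)^{1/2}$ and $D=-i\nabla$. The waveaction spaces $\cH^s$ are defined by
\[
\|z\|_s^2=\|\Lambda^{-1}r\|_{H^s}^2+\|\Lambda\theta\|_{H^s}^2,\qquad \Lambda=([D]/\langle D\rangle)^{1/2}.
\]
The form $\sigma$ identifies $\cH^{-s}$ isometrically with the dual of $\cH^s$. We also put $\varpi=[D]\langle D\rangle$.

\begin{lemma}\label{L1}
For all real $a$ and $s$, $U(t,t')$ is bounded in the norms $\|\varpi^a\cdot\|_0$ and $\|\cdot\|_s$, uniformly for $0\le t,t'\le\tau_*/\delta$. If $(\partial_t-A)y=(\nabla\cdot S_1,S_2)$ with $S_1,S_2$ slow, and $y$ vanishes at some time, then $\w(y)$ is slow.
\end{lemma}

\begin{proof}
Let $P=\delta^2-\nabla\cdot\rho_0\nabla$, $R=1-\frac14\nabla\cdot\rho_0^{-1}\nabla$ and $A_0z=(P\theta,-Rr)$. Then $A=A_0-v_0\cdot\nabla+B$, where $Bz=(-r\nabla\cdot v_0-\delta^2\theta,\ \delta^2cr)$. The energy
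\[
E(z)=\langle P\theta,\theta\rangle+\langle Rr,r\rangle\simeq\|\varpi^{1/2}z\|_0^2
\]
is conserved by $A_0$, and advection changes it at a rate $\mathcal O(\delta E)$.

Elliptic regularity for $P$ and $R$ gives $E(A_0^jz)\simeq\|\varpi^{j+1/2}z\|_0^2$ for integers $j\ge0$. In these norms $B$ is bounded by $C\delta$. The commutator $[\partial_t+v_0\cdot\nabla,A_0]$ is bounded by $C\delta\varpi$, because it has second order and each of its terms contains a derivative of a slow coefficient. Hence $|\frac d{dt}E(A_0^jz)|\lesssim\delta E(A_0^jz)$. This proves the bound for $a=j+\frac12$. Duality and interpolation give all $a$. They also give all $s$, since $\langle D\rangle^s\simeq1+\varpi^{s/2}$ for $s\ge0$.

The source has norm $\mathcal O(\delta^{j+1-d/2})$ in $\|\varpi^{j+1/2}\cdot\|_0$. By Duhamel's formula $y$ has norm $\mathcal O(\delta^{j-d/2})$. This bounds $j$ derivatives in $X$ of $r$ and $\nabla\theta$ in $L^2(dX)$, for every $j$.
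\end{proof}

Next we describe the covariance $\Gamma(t)=\E\,z_1(t)\otimes z_1(t)$ of the linear field $z_1(t)=U(t)z_1(0)$, identifying operators with their kernels. The calculation is the usual one for Wigner matrices \cite{GMMP}, but we need the form of the remainder.

\begin{lemma}\label{L2}
There is a smooth symbol $c_1$, compactly supported in $k\ne0$, such that $\Gamma=\Gamma^{\rm s}+\Gamma^{\rm r}$ with
\[
\Gamma^{\rm s}=\Op(n\,\mathbf e\mathbf e^*+\delta c_1)+\mathrm{c.c.},\qquad
\Gamma^{\rm r}(t)=\big(U(t)\otimes U(t)\big)\Big(Z_0+\int_0^tZ(t')\,dt'\Big).
\]
In every $\cH^s\otimes\cH^s$ we have $\|Z_0\|\lesssim\delta^{1-d/2}$ and $\|Z(t')\|\lesssim\delta^{2-d/2}$.
\end{lemma}

\begin{proof}
The operator $Y=i\Gamma\mathsf J$ satisfies $\dot Y=[A,Y]$, and $i\mathbf e^*\mathsf J=\mathbf l$. The symbol of $A$ is $\mathsf a_0+\delta\mathsf a_1+\mathcal O(\delta^2)$, with
\[
\mathsf a_0=-i(k\cdot v_0-\ob+2\ob\,\mathsf p),\qquad \mathsf p=\mathbf e\mathbf l=\mathsf p^2.
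\]
The ansatz $\Op(n\mathsf p+\delta c)$ solves the equation up to $\mathcal O(\delta^2)$ provided that
\[
\partial_\tau(n\mathsf p)=[\mathsf a_0,c]+[\mathsf a_1,n\mathsf p]
-i\big(\nabla_k\mathsf a_0\cdot\nabla_X(n\mathsf p)-\nabla_k(n\mathsf p)\cdot\nabla_X\mathsf a_0\big).
\]
The terms containing $\nabla_k\mathsf p\cdot\nabla_X\mathsf p$ cancel. The commutators, and the terms with one derivative of $\mathsf p$, are off-diagonal with respect to $\mathsf p$. The diagonal part is therefore Eq.\ (\ref{vlasov}). The off-diagonal part determines $c$, since $\ob\ne0$ on the support of $n$.

By Eq.\ (\ref{data}), $\Gamma(0)=\Op(b\mathbf e)\Op(b\mathbf e)^*+\mathrm{c.c.}$ Thus $\Gamma^{\rm s}$ has an initial error of operator norm $\mathcal O(\delta)$ and a residual of norm $\mathcal O(\delta^2)$. Up to negligible smoothing terms, both are localised in a fixed annulus of wavenumbers, which contains $\mathcal O(\delta^{-d})$ modes. Duhamel's formula and Lemma \ref{L1} finish the proof.
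\end{proof}

We now turn to the interaction of three waves. Let $N=\delta^{-\beta}$, with $\beta>0$ as small as we wish. We write $a\lessapprox a'$ if $a\le C_\beta N^Ca'$ with an exponent $C$ independent of $\beta$. Let $\Pi_L$ be the Fourier projection onto $|k|\le L$, and put $\cK=\Pi_N\cH^0$, so that $\dim\cK\lessapprox\delta^{-d}$.

A tensor defines an operator whenever its indices are divided into two nonempty groups. We denote the largest norm of these operators by $\|\cdot\|_*$. It is at most the Hilbert--Schmidt norm $\|\cdot\|_{HS}$.

\begin{lemma}\label{L3}
For bounded $c(t,x)$, the trilinear form on $\cK$ given by
\[
\mathbf T(\zeta_0,\zeta_1,\zeta_2)=\int_0^T\!\!\int c\,\prod_{i=0}^2w_i(U(t)\zeta_i)\,dx\,dt
\]
satisfies $\|\mathbf T\|_*\lessapprox T^{1/2}\|c\|_\infty$.
\end{lemma}

\begin{proof}
Define $\mathcal B(z\otimes z')=[D]^{1/2}(w_1(z)w_2(z'))$. By the trace theorem, $\mathcal B$ is bounded from $\cH^6\otimes\cH^6$ to $L^2$. Also $\|[D]^{-1/2}w_0(z)\|_{L^2}\lesssim\|z\|_2$. The three arguments of $\mathbf T$ play the same role. By the Cauchy--Schwarz inequality it therefore suffices to prove
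\begin{equation}
\int_0^{\tau_*/\delta}\big\|\mathcal B\,(U(t)\otimes U(t))Z\big\|_{L^2}^2\,dt\lessapprox\|Z\|^2,\qquad Z\in\cK\otimes\cK. \label{bil}
\end{equation}
Put $K=N^2$. By Lemma \ref{L1}, $(1-\Pi_K)U(t)\Pi_N$ is negligible as a map into $\cH^6$. We may thus work on one interval $I$ of length $\ell/\delta$, where $\ell=N^{-C_0}$, with data at wavenumbers $|k|\le K$. The fixed exponent $C_0$ will be taken large. Only a fixed number of derivatives is used in what follows.

\smallskip
{\em Step 1: phases.} Fix $t'=\tau'/\delta\in I$. For $0<|k|\le20K$, solve
\[
\partial_\tau\Theta_k+\omega(\tau,X,\nabla_X\Theta_k)=0,\qquad\Theta_k(\tau')=k\cdot X.
\]
The function $\Theta_k/|k|$ has initial value $\hat k\cdot X$, where $\hat k=k/|k|$, and Hamiltonian $v_0\cdot p+|p|(\rho_0+|k|^2|p|^2/4)^{1/2}$. Near $|p|=1$ this Hamiltonian is smooth in $p$ and in the parameter $|k|^2$, with derivatives $\lessapprox1$. For $|\tau-\tau'|\le2\ell$, the method of characteristics gives
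\[
\Theta_k=k\cdot X-\chi,\qquad \chi=(\tau-\tau')\,\omega(\tau',X,k)+(\tau-\tau')^2|k|\,h(\tau,X,\hat k,|k|^2),
\]
where $h$ and its derivatives are $\lessapprox1$. We set $\Theta_0=0$.

We compare Hessians with $\mathsf H=\nabla_k^2\omega_*$, where $\omega_*=|k|+|k|^3$. Its radial eigenvalue is $6|k|$ and its angular eigenvalue is $|k|^{-1}+3|k|$. Write
\[
|k|h(\hat k,|k|^2)=|k|h(\hat k,0)+|k|^3h_1(\hat k,|k|^2).
\]
The Hessian of the first term is $\lessapprox|k|^{-1}$ and annihilates $k$. That of the second is $\lessapprox|k|$. Both are therefore $\lessapprox\mathsf H$ as quadratic forms, and the same applies to $\omega$. In the other direction,
\[
\ob'\ge\rho_0^{1/2},\qquad \ob''=\frac{|k|(6\rho_0+|k|^2)}{8(\rho_0+|k|^2/4)^{3/2}},
\]
so $\nabla_k^2\omega\gtrapprox\mathsf H$. For $C_0$ large, and with $\partial=\partial_{\tau,X}$, we obtain
\begin{equation}
|\nabla_k\partial^\alpha\chi|\lessapprox1,\qquad \pm\nabla_k^2\partial^\alpha\chi\lessapprox\mathsf H,\qquad \nabla_k^2\partial_\tau\chi\gtrapprox\mathsf H. \label{hess}
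\end{equation}
The upper bounds gain a factor $\ell$ if $\partial^\alpha$ contains no $\tau$-derivative. The exponents here and in Step 2 do not depend on $C_0$.

\smallskip
{\em Step 2: an approximate propagator.} An {\em amplitude} will mean a function whose $(\tau,X)$-derivatives are $\lessapprox1$. No regularity in $k$ is required. For amplitudes $a_k$, consider the lattice sums
\[
\Sigma[u]=\delta^{d/2}\sum_{|k|\le2K}u_k\,a_k(\tau,X)\,e^{\pm i\Theta_k/\delta}.
\]
By Eq.\ (\ref{hess}), $|\nabla_X(\Theta_k-\Theta_{k'})|\ge\frac12|k-k'|$, and the higher derivatives are $\lessapprox|k-k'|$. Integration by parts and Schur's test give the case $s=0$ of
\begin{equation}
\|[D]^s\Sigma[u]\|_{L^2}\lessapprox\|[k]^su\|_{\ell^2},\qquad |s|\le1. \label{sum}
\end{equation}
The case $s=1$ follows by differentiation. For $s=-1$ and $k\ne0$ we use
\[
ae^{i\Theta/\delta}=\nabla_x\cdot(\mathbf be^{i\Theta/\delta})-\delta(\nabla_X\cdot\mathbf b)e^{i\Theta/\delta},\qquad
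\mathbf b=-ia\nabla_X\Theta/|\nabla_X\Theta|^2,
\]
while the term $k=0$ is immediate. Interpolation gives the other values of $s$.

For $k\ne0$ and a constant vector $\zeta$, write $\zeta=y_+(X)\mathbf e+y_-(X)\bar{\mathbf e}$ at $(\tau',X,k)$. Define
\[
W(t,t')(\zeta e^{ik\cdot x})=y_+\mathbf e(\tau,X,\nabla_X\Theta_k)e^{i\Theta_k/\delta}
+y_-\bar{\mathbf e}(\tau,X,\nabla_X\Theta_{-k})e^{-i\Theta_{-k}/\delta},
\]
and let $W$ leave constants unchanged. Then $W(t',t')$ is the identity on the range of $\Pi_{2K}$.

In $\mathcal E=(\partial_t-A)W$ the leading terms cancel. Relative to the size of the wave, those left in the density equation are $\lessapprox\delta[k]^{1/2}+\delta^2[k]^{-1/2}\lesssim\delta[k]^{1/2}$. Those left in the phase equation are $\lessapprox\delta[k]^{-1/2}$. The same bounds hold for $k=0$. Thus the two components of $Wz$, and those of $\delta^{-1}\mathcal Ez$, are finite sums of terms $\Sigma[[k]^{1/2}u]$ and $\Sigma[[k]^{-1/2}u]$ respectively. Here $u$ is linear in $z$ and $\|u\|\lessapprox\|z\|_0$. By Eq.\ (\ref{sum}),
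\begin{equation}
\|W\|\lessapprox1,\qquad\|\mathcal E\|\lessapprox\delta\qquad\text{in }\cH^0. \label{par}
\end{equation}
Finally, $|\nabla_X\Theta_k-k|\le\frac12$. Integration by parts shows that, for $L\le2K$, both operators map the range of $\Pi_L$ into that of $\Pi_{L+1}$, up to an error $\lessapprox\delta^5$ in $\cH^6$.

\smallskip
{\em Step 3: the estimate for $W\otimes W$.} Each $w(Wz)$ is a sum of terms $\Sigma[[k]^{1/2}u]$. Up to complex conjugation, we must therefore consider
\[
G=\delta^d\sum_{k_1,k_2}Z(k_1,k_2)\,[k_1]^{1/2}[k_2]^{1/2}\,a_{k_1k_2}\,e^{i(\Theta_{k_1}\pm\Theta_{k_2})/\delta}.
\]
Put $k=k_1\pm k_2$. Let $\nu=\delta+|k_1|+|k_2|$ for the upper sign, and $\nu=\delta+|k|$ for the lower sign. We claim that
\begin{equation}
\|G\|_{L^2(I\times\mathbb T_\delta)}\lessapprox\|\nu^{-1/2}Z\|_{\ell^2}. \label{claim}
\end{equation}
Applying $\nabla_x$ replaces each amplitude by $\nu$ times an amplitude. The claim then also gives $\|[D]G\|\lessapprox\|\nu^{1/2}Z\|$, and interpolation gives the required bound $\|[D]^{1/2}G\|\lessapprox\|Z\|$.

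There are $\lessapprox\delta^{-d}$ terms with $\nu\le10\delta$. Their sum is pointwise $\lessapprox\delta^{d/2}\|Z\|$, which proves Eq.\ (\ref{claim}) for them.

For the other terms, we dominate the space-time integral by one with a smooth cutoff in $(\tau,X)\in\mathbb R^{1+d}$. Moving $k_i$ within a lattice cell changes $e^{i\Theta_{k_i}/\delta}$ by an amplitude factor. We can thus write the sum exactly as an integral over $k_1,k_2$, with $Z$ replaced by the step function $\delta^{-d}Z$, whose $L^2$ norm is $\|Z\|_{\ell^2}$.

We use coordinates $(k,\varrho,\xi)$ chosen as follows.
\begin{itemize}
\item For the upper sign, $k_{1,2}=k/2\pm\varrho\xi$ with $\varrho>0$ and $|\xi|=1$. The Jacobian is $\mathcal J=\varrho^{d-1}$.
\item For the lower sign, $k_{1,2}=p\pm k/2$ with $p=\varrho\hat k+\sum_{i<d}\xi_ie_i(\hat k)$. We restrict $k$ to one orthant at a time, on which $e_i$ is a smooth orthonormal frame of $k^\perp$. Here $\mathcal J=1$.
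\end{itemize}
The phase is $k\cdot X-\Omega$, with $\Omega=\chi(k_1)\pm\chi(k_2)$. Define $\Omega_*$ in the same way from $\omega_*$. For either sign, with $e$ the unit vector along $k_1-k_2$,
\[
\partial_\varrho\Omega=e\cdot\big(\nabla_k\chi(k_1)-\nabla_k\chi(k_2)\big)=\int_{[k_2,k_1]}\nabla_k^2\chi(e,e)\,ds.
\]
Equation (\ref{hess}) and $\mathsf H\ge3|k|$ now give
\begin{gather}
|\partial_\varrho\partial^\alpha\Omega|\lessapprox\partial_\varrho\Omega_*,\qquad \partial_\varrho\partial_\tau\Omega\gtrapprox\partial_\varrho\Omega_*, \label{mono}\\
\partial_\varrho\Omega_*\gtrsim|k_1-k_2|\,(|k_1|+|k_2|)\gtrapprox\nu\,[k_1][k_2]\,\mathcal J. \label{weight}
\end{gather}
The last inequality is asserted on the support of $Z$. Segments through the origin are covered by continuity.

We also have $|\nabla_k\partial^\alpha\Omega|+|\nabla_k\Omega_*|\lessapprox1$ at fixed $\varrho,\xi$. This is immediate for the upper sign. For the lower sign, $|\nabla_kp|\lesssim|p|/|k|$, while Eq.\ (\ref{hess}) gives $|\nabla_p\partial^\alpha\Omega|\lessapprox\min(1,|k|/|p|)$, and likewise for $\Omega_*$. The upper bounds on $\Omega$ again gain $\ell$ when there is no $\tau$-derivative.

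Fix $\xi$. Let $\Psi$ be the difference of the phases at $(k,\varrho)$ and $(k',\varrho')$, and put
\[
d_1=|k-k'|,\qquad d_2=|\Omega_*(k,\varrho)-\Omega_*(k,\varrho')|.
\]
Passing through the point $(k,\varrho')$ and using Eq.\ (\ref{mono}), we find that the derivatives of $\Psi$ are $\lessapprox d_1+d_2$. We also find, with $C$ independent of $C_0$,
\[
|\nabla_X\Psi|\ge d_1-\ell N^C(d_1+d_2),\qquad |\partial_\tau\Psi|\ge N^{-C}d_2-N^Cd_1.
\]
Use the second inequality if $d_2\ge N^{2C+1}d_1$, and the first otherwise. For $C_0$ large this gives $|\nabla_{\tau,X}\Psi|\gtrapprox d_1+d_2$.

Now replace $\varrho$ by the increasing variable $u=\Omega_*(k,\varrho)$. Since $|k-k'|+|u-u'|\lessapprox d_1+d_2$, integration by parts bounds the space-time inner product of the two waves by
\[
\lessapprox\delta^{-d-1}\big(1+\delta^{-1}|k-k'|+\delta^{-1}|u-u'|\big)^{-d-2}.
\]
By Schur's test, the contribution of this $\xi$ to $G$ has squared norm
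\[
\lessapprox\iint|Z|^2\,\frac{[k_1][k_2]\,\mathcal J^2}{\partial_\varrho\Omega_*}\,dk\,d\varrho
\lessapprox\iint\frac{|Z|^2}{\nu}\,\mathcal J\,dk\,d\varrho,
\]
where we used Eq.\ (\ref{weight}). The variable $\xi$ ranges over a set of measure $\lessapprox1$, so Eq.\ (\ref{claim}) follows.

\smallskip
{\em Step 4: the exact propagator.} Let $\mathfrak c(L)$ be the supremum over $t'\in I$ of the norm of
\[
Z\mapsto\mathcal B\,\big(U(t,t')\Pi_L\otimes U(t,t')\Pi_L\big)Z
\]
as a map into $L^2(\{t\in I:t\ge t'\}\times\mathbb T_\delta)$. Duhamel's formula reads
\[
(U\otimes U)(t,t')=(W\otimes W)(t,t')-\int_{t'}^t(U\otimes U)(t,s)\,(\mathcal E\otimes W+W\otimes\mathcal E)(s,t')\,ds.
\]
We apply Step 3 to the first term and Eq.\ (\ref{par}) to the second. The part that leaves the range of $\Pi_{L+1}\otimes\Pi_{L+1}$ is bounded in $\cH^6\otimes\cH^6$. For $C_0$ large, the result is
\[
\mathfrak c(L)\le C_\beta N^C+\tfrac12\,\mathfrak c(L+1),\qquad K\le L\le2K-1.
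\]
Since $\mathfrak c(2K)\lessapprox\delta^{-1/2}$ and $2^{-K}$ is negligible, iteration gives $\mathfrak c(K)\lessapprox1$. Summing over the intervals proves Eq.\ (\ref{bil}).
\end{proof}

\section{Control of the Hierarchy of Correlations}

A {\em network} is a finite graph with a finite index set on each edge and a tensor $\mathbf T_v$ at each vertex. Its value is the product of the tensors, summed over all indices. A {\em bridge} is an edge whose removal disconnects its component. The next lemma is a variant for general tensors of the bound in \cite{MS}.

\begin{lemma}\label{L4}
Suppose that all degrees in a network are at most three, and that some vertices of degree at most two are marked. Assume that each component has at least two marked vertices, and that each side of every bridge has at least one. Then the absolute value of the network is at most
\[
\prod_{v\ \rm marked}\|\mathbf T_v\|_{HS}\prod_{v\ \rm unmarked}\|\mathbf T_v\|_*.
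\]
\end{lemma}

\begin{proof}
Consider one component. Add a cycle with one new vertex for each marked vertex, and join corresponding vertices. Give the new edges a single index value and the new vertices the tensor $1$. The value is unchanged. The new graph has no bridge and its degrees are at most three, so it has neither a loop nor a cut vertex.

We use the $st$-numbering theorem \cite{LEC}: given an edge of a connected graph without cut vertices, the vertices can be ordered so that the ends of that edge come first and last, and every other vertex has both an earlier and a later neighbour. Apply it to an edge of the new cycle. Read each tensor as an operator from its earlier edges to its later ones. The value is then a composition of these operators, each tensored with an identity, and the bound follows.
\end{proof}

We define the terms of the expansion $z\sim\sum_j\epsilon^jz_j$, for $j\ge2$, by $z_j(0)=0$ and
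\begin{equation}
(\partial_t-A)z_j=1_{j=2}\,\epsilon^{-2}F_0+\sum_{m\ge2}\ \sum_{j_1+\dots+j_m=j}F_m(z_{j_1},\dots,z_{j_m}). \label{rec}
\end{equation}
The term $\epsilon^{-2}F_0$ is slow in case (i) and vanishes on a uniform background. Let $L_j$ be the coefficient of $\epsilon^j$ in the formal expansion of $F'(\sum_i\epsilon^iz_i)$, with the $z_i$ held fixed. The corresponding terms of the linearised propagator are
\[
\Phi_0=U,\qquad \Phi_j(t,t')=\sum_{i=1}^j\int_{t'}^t\Phi_{j-i}(t,s)L_i(s)U(s,t')\,ds.
\]
We write $Y\prec a$ if $(\E|Y|^p)^{1/p}\le C_{p,\eta}\delta^{-\eta}a$ for all $p<\infty$ and $\eta>0$.

\begin{proposition}\label{P5}
For every $j\ge1$ and every $\alpha$, and for some $s=s(j)$,
\begin{align}
\sup_{t\le T}\|\partial_x^\alpha\w(z_j)\|_{L^\infty}&\prec\lambda^jT^{-1/2}, \label{a}\\
\sup_{t\le T}\delta^{d/2}\|\w(z_j)\|_{L^2}&\prec\lambda^{j-1}, \label{b}\\
\sup_{t'\le t\le T}\|\Phi_j(t,t')\|_{H^{-2}\to H^{-s}}&\prec\delta^{-2}\lambda^j. \label{c}
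\end{align}
The bounds are uniform for $b$ in bounded subsets of $\mathcal S$.
\end{proposition}

\begin{proof}
{\em Step 1: diagrams.} Duhamel's formula writes $U(t)^{-1}z_j(t)$ as a finite sum of rooted trees. A leaf is either $z_1(0)$, of order one, or the response to $\epsilon^{-2}F_0$, of order two. The orders add up to $j$. By Eq.\ (\ref{vertex}) and the invariance of $\sigma$, a vertex with $m$ children carries a form
\begin{equation}
\int dt\int c\,\prod_{i=0}^mw_i(U(t)\zeta_i)\,dx, \label{node}
\end{equation}
and its time precedes that of its parent. The trees for $U(t)^{-1}\Phi_j(t,t')U(t')$ have one further leaf, the {\em input}.

We evaluate expectations of products of trees by Wick's theorem. Each pair of Gaussian leaves becomes a vertex of degree two carrying $\Gamma(0)$. In $\cH^0\otimes\cH^0$ we have $\|\Gamma(0)\|_*\lesssim1$ and $\|\Gamma(0)\|_{HS}\lesssim\delta^{-d/2}$.

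Call the subtree below an edge {\em closed} if it does not contain the input and its Gaussian leaves are paired among themselves. Its order is even. The sum of all closed subtrees of order $i$ in a given position is $\E z_i$.

\smallskip
{\em Step 2: mean fields.} A {\em slow insertion} of order $i$ is a deterministic field $y$ with
\begin{equation}
\|\partial_X^\alpha\w(y)\|_\infty\prec T^{i/2-1}\quad\text{for all }\alpha. \label{ins}
\end{equation}
We absorb such a field into the coefficient $c$ of its parent vertex, but continue to count its order.

On a uniform background we use induction on $j$ and show that $\E z_i$ is a slow insertion for $i\le j$. Its source has the form $(\nabla\cdot S_1,S_2)$. Each component of $S$ is a sum of expected products of at least two factors $w(z_{j'})$ of total order $i$. Equation (\ref{a}) at lower orders gives $|S|\prec T^{i/2-1}$. Translation invariance of the equation and of the Gaussian law gives
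\[
S[b](t,x)=S[b(\cdot+X,\cdot)](t,0).
\]
Now $S[b](t,0)$ is a homogeneous polynomial in $(b,\bar b)$. By polarisation, the associated multilinear form obeys the same bound on bounded subsets of $\mathcal S$. Derivatives in $X$ fall only on its arguments, so $|\partial_X^\alpha S|\prec T^{i/2-1}$. Lemma \ref{L1} gives Eq.\ (\ref{ins}). We replace the maximal closed subtrees by these insertions, and no closed subtree remains.

In case (i) we sum only the closed subtrees of order two. We split $\E z_2$ according to Lemma \ref{L2}. The part driven by $\Gamma^{\rm s}$ and $\epsilon^{-2}F_0$ is a slow insertion, by Lemma \ref{L1}. The other part is a vertex with two children joined by $Z_0+\int Z(t')\,dt'$. We call it a {\em remainder loop}, and we treat $t'$ as one more time variable.

\smallskip
{\em Step 3: reduction to networks.} We may insert $\Pi_N$ on every edge. To see this, expand the pair tensors in product vectors. Lemma \ref{L1} and the product rule bound each subtree without the input by $C_s\delta^{-C}$ in $\cH^s$, with $C$ independent of $s$. The action of $1-\Pi_N$ on it is thus negligible. On the path from the input to the root, each vertex loses a fixed number of derivatives. A factor $1-\Pi_N$ on this path gives an operator $H^{-2}\to H^{-s}$ of norm $\prec\delta^{-C_j}N^{-s}$. This is smaller than any prescribed power of $\delta$ when $s$ is large.

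Next we replace each time-ordering factor $1_{t_v>t_{v'}}$ by a partial Fourier series in $t_v-t_{v'}$, of period $2T$, with $\delta^{-M}$ terms. The partial sums are uniformly bounded, and the error is an arbitrarily high power of $\delta$ for large $M$. The coefficients have $\ell^1$ norm $\mathcal O(\log\delta^{-1})$. At the cost of logarithms, each vertex now has its own time integral, with an additional bounded factor in $c$.

\smallskip
{\em Step 4: vertices.} A vertex with two children, neither of them a slow insertion, costs $\lessapprox T^{1/2}$ by Lemma \ref{L3}.

At any other vertex we fix the time, at a cost $T$. We write the integral in Eq.\ (\ref{node}) as an average of sums over shifted grids of spacing comparable to one. Sampling $w_i(U(t)\zeta)$ on such a grid maps $\cK$ to $\ell^2$ with norm $\lessapprox1$. What remains is the diagonal tensor $c(x_0)1_{x_0=x_1=\cdots}$. We represent it as a ring of three-index Kronecker tensors, one of which also carries $c$. The others have $\|\cdot\|_*=1$. All degrees are now at most three, and no bridge has been created.

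Allot $T^{(m-1)/2}$ to a vertex with $m$ children, and $T^{(i-1)/2}$ to a slow insertion of order $i$. The cost $T$ is covered when $m\ge3$. It is also covered when $m=2$ and a child is slow, because Eq.\ (\ref{ins}) saves a factor $T^{1/2}$. The allotments multiply to $T^{(j-1)/2}$ for a tree of $z_j$, and to $T^{j/2}$ for a tree of $\Phi_j$.

\smallskip
{\em Step 5: marks.} Every vertex of a tree is joined to its root, and every pair vertex has two edges. Hence a side of a bridge that contains no root and no input is a closed subtree. In case (i) we put one mark in each minimal closed subtree that remains. These subtrees are disjoint, and there are three possibilities.
\begin{itemize}
\item For a remainder loop, we mark the vertex carrying $Z_0$ or $Z(t')$. Including the integral over $t'$, the cost is $\lesssim\delta^{1-d/2}\le q^2$.
\item If the order is at least four and the subtree contains a Gaussian pair, we mark that pair. The cost is $\lesssim\delta^{-d/2}=q^4$.
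\item Otherwise the subtree is a single vertex whose children are all slow, so its order is at least four. We mark this vertex of degree one. Estimating its coefficient in $L^2$ costs the additional factor $\delta^{-d/2}=q^4$.
\end{itemize}
Thus the marks cost at most one factor $q$ for each unit of order. On a uniform background none is needed.

\smallskip
{\em Step 6: the three bounds.} For $\E|\partial^\alpha w(z_j)(t,x)|^2$ there are two trees. Each root ends in the functional $\zeta\mapsto\partial^\alpha w(U(t)\zeta)(x)$, which has norm $\lessapprox1$ and which we mark. A tree that is itself a slow insertion is just a scalar factor. A component with only one root is a closed tree and so has a second mark. Lemma \ref{L4} gives the bound $T^{j-1}q^{2j}$.

For $\E\|w(z_j)\|_{L^2}^2$ the two roots meet at a vertex of Hilbert--Schmidt norm $\lessapprox\delta^{-d/2}$, which we mark. A slow insertion at a root is absorbed into this vertex, and the case of two such insertions is immediate. If Step 5 supplied another mark, the bound is
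\[
\delta^{-d/2}T^{j-1}q^{2j}\le\delta^{-d}\lambda^{2j-2}.
\]
Otherwise there is a Gaussian pair. Marking it gives $\delta^{-d}T^{j-1}$.

Since $\beta$ is arbitrary, the powers of $N$ are absorbed in $\prec$. Gaussian hypercontractivity \cite{janson} bounds the higher moments of these polynomials by their second moments. This proves Eqs.\ (\ref{a}) and (\ref{b}) at fixed arguments.

Finally, let $Y$ be the truncated version of $U(t)^{-1}\Phi_jU(t')$ on $\cK$. In the diagrams for $\E\,\mathrm{Tr}(Y^*Y)^p$, all roots and inputs lie on one cycle. Insert two marked identity vertices on that cycle. Lemma \ref{L4} gives
\[
\E\|Y\|^{2p}\prec\delta^{-d}(N^{C_j}\lambda^j)^{2p}.
\]
Passing from $H^{-2}$ to $\cK$, and back to $L^2$, costs $\lesssim N^2\delta^{-1}$. Choose $\beta$ so that $N^{C_j+2}\le\delta^{-1}$, then choose $s$ as in Step 3, and take $p$ large. This gives Eq.\ (\ref{c}) at fixed times.

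All these quantities have Lipschitz constants $\prec\delta^{-C}$ in their arguments. A net of polynomial size and high moments therefore give the suprema.
\end{proof}

\section{Stability of the Expansion}

Put $z^{\rm a}=\sum_{j\le J}\epsilon^jz_j$, and let $\psi^{\rm a}$ be the corresponding field. The estimate (\ref{c}) loses derivatives. We recover them by returning to the semilinear equation (\ref{GP}).

\begin{proposition}\label{P6}
For every $M$ there is $J$ such that, for small $\delta$, the following holds on an event $\mathcal G$ of probability at least $1-\delta^M$. The solution $\psi$ is smooth and has no zero on $[0,T]$, and throughout this interval
\begin{equation}
\|z-z^{\rm a}\|_{H^4}\le\delta^M,\qquad\|\w(z)\|_\infty\lesssim\delta^{\kappa/2},\qquad
\delta^{d/2}\|\w(z-\epsilon z_1)\|_{L^2}\lesssim\epsilon\,\delta^{\kappa/2}. \label{good}
\end{equation}
\end{proposition}

\begin{proof}
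In both theorems $\epsilon$ is bounded below by a power of $\delta$, so we may assume $\delta^M\le\epsilon\delta^{\kappa/2}$. Fix $J$, and take $s\ge2$ for which Eq.\ (\ref{c}) holds for all $j\le J$. By Eq.\ (\ref{small}) and Markov's inequality, outside an event of negligible probability,
\[
\epsilon^j\|\partial^\alpha\w(z_j)\|_\infty\le\delta^{\kappa j/2},\qquad
\epsilon^j\|\Phi_j\|_{H^{-2}\to H^{-s}}\le\delta^{\kappa j/2-2}
\]
for $j\le J$ and any fixed number of derivatives. Likewise $\epsilon^j\delta^{d/2}\|\w(z_j)\|_{L^2}\le\epsilon\delta^{\kappa/2}$ for $2\le j\le J$. These inequalities define $\mathcal G$.

On $\mathcal G$, $|\psi^{\rm a}|$ is bounded below. By Eq.\ (\ref{rec}), as many space and time derivatives of $\psi^{\rm a}$ as we need are bounded. Taylor's theorem shows that $z^{\rm a}$ and $\psi^{\rm a}$ satisfy their equations up to $\mathcal O(\eta)$ in $W^{4,\infty}$, where $\eta=\delta^{\kappa J/2}$.

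Consider the linearised equation
\begin{equation}
ie_t=he+u\bar e+f,\qquad e(0)=0,\qquad h=-\tfrac12\Delta+2|\psi^{\rm a}|^2,\quad u=(\psi^{\rm a})^2. \label{lin}
\end{equation}
All suprema below are over $[0,T]$.

\smallskip
{\em A bound in a weak norm.} Define the real pair $\zeta=(\tilde r,\tilde\theta)$ by $e=\psi^{\rm a}\big(\tilde r/(2|\psi^{\rm a}|^2)+i\tilde\theta\big)$. Linearising the equivalence between Eqs.\ (\ref{GP}) and (\ref{mad}) gives
\[
\partial_t\zeta=(A+F'(z^{\rm a}))\zeta+\tilde f,\qquad\|\tilde f\|_{L^2}\lesssim\|f\|_{L^2}+\eta\|e\|_{L^2}.
\]
For $\Phi=\sum_{j\le J}\epsilon^j\Phi_j$, the definition of $\Phi_j$ gives
\[
\partial_{t'}\Phi+\Phi\,(A+F'(z^{\rm a}))=\sum_{j\le J}\epsilon^j\Phi_j\Big(F'(z^{\rm a})-\sum_{i\le J-j}\epsilon^iL_i\Big).
\]
The bracket is a second-order operator with coefficients $\mathcal O(\delta^{\kappa(J-j)/2})$. The right side therefore has norm $\lesssim\delta^{-2}\eta$ from $L^2$ to $H^{-s}$. Integrating $\partial_{t'}(\Phi\zeta)$ yields
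\begin{equation}
\sup\|e\|_{H^{-s}}\lesssim\delta^{-3}\sup\big(\|f\|_{L^2}+\eta\|e\|_{L^2}\big). \label{weak}
\end{equation}

\smallskip
{\em Recovery of derivatives.} We decouple $e$ from $\bar e$ at high wavenumbers, in the manner of Taylor \cite{taylor}. Orders refer to pseudodifferential operators with symbols in the standard class $S_{1,0}$, uniformly in $\delta$. For $S(t)$ of order $-2$, put
\[
\mathsf R=u+i\dot S-Sh-hS+S\bar uS.
\]
If $\mathsf R$ has order $-j\le0$, replacing $S$ by $S+\mathsf R(1-\Delta)^{-1}$ lowers that order by one. Starting from $S=0$, we can thus make $\mathsf R$ of order $-s$. We then cut $S$ off below a large fixed wavenumber. This changes $\mathsf R$ by a smoothing operator and makes $\|S\|\le\frac12$ on $L^2$ and on $H^{\pm s}$.

Set $y=e+S\bar e$, $\mathsf L=h-S\bar u$ and $G=1-SS^*$. Direct calculation gives
\[
iy_t=\mathsf Ly+\mathsf R\bar e+f-S\bar f,\qquad
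i\dot G=\mathsf LG-G\mathsf L^*+S\mathsf R^*-\mathsf RS^*.
\]
The terms containing $\mathsf L$ cancel in the derivative of $\langle G^{-1}y,y\rangle\simeq\|e\|_{L^2}^2$. Since $G^{-1}$ is bounded on $H^{-s}$,
\[
\Big|\frac d{dt}\langle G^{-1}y,y\rangle\Big|\lesssim\|e\|_{L^2}\big(\|e\|_{H^{-s}}+\|f\|_{L^2}\big).
\]
Hence $\sup\|e\|_{L^2}\lesssim\delta^{-1}\sup(\|e\|_{H^{-s}}+\|f\|_{L^2})$. If $\eta\ll\delta^4$, Eq.\ (\ref{weak}) now gives $\sup\|e\|_{L^2}\lesssim\delta^{-4}\sup\|f\|_{L^2}$. Differentiating Eq.\ (\ref{lin}) in $x$ adds only lower derivatives of $e$ to the forcing. Therefore
\[
\sup\|e\|_{H^4}\lesssim\delta^{-20}\sup\|f\|_{H^4}.
\]
The exponent does not depend on $J$, and the estimate also holds on every shorter time interval.

\smallskip
{\em The nonlinear error.} The difference $e=\psi-\psi^{\rm a}$ solves Eq.\ (\ref{lin}) with
\[
\|f\|_{H^4}\lesssim\|e\|_{H^4}^2+\|e\|_{H^4}^3+\delta^{-2}\eta.
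\]
For $J$ large, local existence and a continuity argument give $\|e\|_{H^4}\lesssim\delta^{-22}\eta$ on $[0,T]$. Thus $\psi$ has no zero. Taking the logarithm of $\psi/\psi^{\rm a}$ gives the first bound in Eq.\ (\ref{good}), and the other two follow from the definition of $\mathcal G$.
\end{proof}

\section{Kinetics and Two-Fluid Equations from the Classical Field}

\begin{proof}[Proof of Theorem \ref{T1}]
The absence of zeros is part of Proposition \ref{P6}.

The test function $f$ vanishes near $k=0$, and $\theta$ is bounded by a power of $\delta^{-1}$. Up to a negligible error, $\mathcal N_f(z)$ is therefore a bounded quadratic form in $\w(z)\in L^2(dX)$. Equation (\ref{good}) gives $\epsilon^{-2}\mathcal N_f(z)-\mathcal N_f(z_1)\to0$ in probability. By Lemma \ref{L2} and the relations $\mathbf l\mathbf e=1$, $\mathbf l\bar{\mathbf e}=0$,
\[
\E\,\mathcal N_f(z_1)=\delta^d\,\mathrm{Tr}\big(\Op(f\mathbf l^*\mathbf l)\Gamma\big)=(2\pi)^{-d}\iint fn\,dX\,dk+\mathcal O(\delta).
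\]
Moreover, $\mathcal N_f(z_1)$ is a quadratic form of norm $\mathcal O(\delta^d)$ in $\mathcal O(\delta^{-d})$ Gaussians. Its variance is $\mathcal O(\delta^d)$, and Eq.\ (\ref{lim1}) follows.

The same reasoning applies to quadratic expressions in $\w(z)$, integrated against smooth functions of $X$ or of $(\tau,X)$. Inserting the components of $\mathbf e$, and using
\[
\frac{|k|^2}{2\gamma^2}-\frac{|k|^2\gamma^2}{8\rho_0^2}=\frac{|k|^2}{2\ob}=\frac{\partial\ob}{\partial\rho_0},
\]
we obtain
\begin{equation}
\epsilon^{-2}\,r\nabla\theta\to\mathbf j_n,\qquad
\epsilon^{-2}\Big(\frac{|\nabla\theta|^2}2+\frac{r\Delta r}{4\rho_0^2}+\frac{|\nabla r|^2}{8\rho_0^2}\Big)\to\mu_n. \label{flux}
\end{equation}
The second component of $-F_0-F(z)$ differs from the bracket by $\mathcal O(\delta^2+\delta|\w|^2+|\w|^3)$. This is $o(\epsilon^2)$ in $L^1(dX)$, by Eq.\ (\ref{good}) and $\delta\ll\epsilon$.

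Let $(\rho',\varphi')$ solve Eqs.\ (\ref{mean}) without sources, with arbitrary smooth values at the time $\tau$. Let $z'$ solve $\partial_tz'=Az'$ and equal $(\rho',\varphi'/\delta)$ at that time. By Lemma \ref{L1},
\[
r'=\rho'+\mathcal O(\delta^2),\qquad\nabla\theta'=\nabla_X\varphi'+\mathcal O(\delta^2),\qquad\|\varpi^jz'(0)\|_0\lesssim\delta^{j-2}.
\]
Since $\|\varpi^{-j}z_1(0)\|_0\prec\delta^{-d/2}$ for every $j$, the pairing $\sigma(z',z)$ is negligible at $t=0$. We integrate $\frac d{dt}\sigma(z',z)=\sigma(z',F_0+F(z))$, multiply by $\delta^{d+1}\epsilon^{-2}$, and use Eq.\ (\ref{flux}):
\[
\epsilon^{-2}\int(\varphi'r-\rho'\,\delta\theta)\,dX\ \longrightarrow\ \int_0^\tau\!\!\int(\nabla_X\varphi'\cdot\mathbf j_n+\rho'\mu_n)\,dX\,d\tau'.
\]
By Eqs.\ (\ref{mean}), the right side equals $\int(\varphi'\rho_2-\rho'\varphi_2)\,dX$ at the time $\tau$. This proves the first limit in Eq.\ (\ref{lim2}). The second follows from Eq.\ (\ref{flux}) and the identity $\mathrm{Im}\,\bar\psi\nabla\psi=(\rho_0+r)(v_0+\nabla\theta)$.
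\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $T=t$ and $M$ large. Propositions \ref{P5} and \ref{P6} allow us to replace $\E[1_{\mathcal G}\mathcal N_f(z)]$ by $\E\,\mathcal N_f(z^{\rm a})$, with an error $o(\epsilon^4t)$. Odd powers of $\epsilon$ have zero expectation. By Eq.\ (\ref{b}), the terms of order six and higher are $\prec\epsilon^2(\epsilon^2t)^2$, and so are $o(\epsilon^4t)$. The coefficient of $\epsilon^2$ is $\delta^d\sum_kfn$, which differs negligibly from $\int fn\,dk$.

It remains to compute the coefficient of $\epsilon^4$. Let $a_k=\mathbf l\hat z_k$, where $\hat z_k$ are the coefficients in the orthonormal Fourier basis. The zero mode plays no role: the mean of $r$ remains zero, and the mean of $\theta$ does not enter the Hamiltonian. The cubic part of the Hamiltonian is
\[
H_3=\int\Big(\frac{r|\nabla\theta|^2}2-\frac{r|\nabla r|^2}{8\rho_0^2}\Big)dx
=\frac12\Big(\frac\delta{2\pi}\Big)^{d/2}\sum_{k_1,k_2}V\,\bar a_{k_3}a_{k_1}a_{k_2}+\mathrm{c.c.}+\cdots,
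\]
where the omitted terms contain $aaa$ or $\bar a\bar a\bar a$. The linear flow preserves $\mathcal N_f=\delta^d\sum f|a_k|^2$. In the interaction picture the required coefficient is thus
\[
\int_0^t\E\{\mathcal N_f,H_4(s)\}\,ds+\int_0^t\!\!\int_0^s\E\{\{\mathcal N_f,H_3(s)\},H_3(s')\}\,ds'\,ds,
\]
with $H_4$ the quartic part and the Poisson brackets evaluated at $z_1(0)$.

The initial law is invariant under independent rotations of the phases of the $a_k$. The first term therefore vanishes. In the second, each monomial contributes only with its complex conjugate. The terms $aaa$ oscillate at frequencies bounded below and contribute $\mathcal O(1)$. Triads with a repeated wavenumber contribute $\mathcal O(\delta^dt^2)=o(t)$.

For any other triad, put $\mathsf v=(\delta/2\pi)^{d/2}V$ and $\Omega=\ob_3-\ob_1-\ob_2$. Its equations of motion give
\begin{align*}
\tfrac d{dt}|a_3|^2&=-\tfrac d{dt}|a_1|^2=-\tfrac d{dt}|a_2|^2=2\mathsf v\,\mathrm{Im}(\bar a_3a_1a_2e^{i\Omega t}),\\
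\tfrac d{dt}(\bar a_3a_1a_2)&=i\mathsf ve^{-i\Omega t}\big(|a_1a_2|^2-|a_3a_1|^2-|a_3a_2|^2\big).
\end{align*}
Summing over unordered pairs $\{k_1,k_2\}$, we find that the coefficient is
\[
\frac{\pi t}{(2\pi)^d}\,\delta^{2d}\sum_{k_1,k_2}\Xi\,\mathcal F_t(\Omega)+o(t),\qquad
\mathcal F_t(\Omega)=\frac{2\sin^2(\Omega t/2)}{\pi t\Omega^2}.
\]

The weight $\Xi$ is continuous and compactly supported. On its support at least two of the three wavenumbers are bounded away from zero, and $\Xi=\mathcal O(|k_i|)$ as the remaining one tends to zero. There is no resonance near $k_3=0$. Where no wavenumber vanishes, $\nabla_{k_1}\Omega\ne0$ by the strict convexity of $\ob$. Near $k_2=0$,
\[
\hat k_1\cdot\nabla_{k_2}\Omega\ge\ob'(|k_1|)-\ob'(0)-\mathcal O(|k_2|)>0,
\]
and the same holds with the indices exchanged.

It follows that $t/(1+t^2\Omega^2)$ has a bounded integral over a neighbourhood of the support. Across a lattice cell, $\mathcal F_t(\Omega)$ varies by $\mathcal O(\delta t)$ times this function. Since $\delta t\to0$, the sum differs from the corresponding integral by $o(1)$. Small neighbourhoods of $k_1=0$ and $k_2=0$ contribute arbitrarily little, uniformly in $t$. Elsewhere the coarea formula and $\mathcal F_t\to\delta_{\rm D}$ give the stated limit.
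\end{proof}

Several parts of the programme of SBR remain unproved. On a nonuniform background we have not covered the range $\delta^{1/2+d/8}\lesssim\epsilon\ll\delta^{1/2}$. The loss comes from Step 5 of Proposition \ref{P5}, and it would disappear if the mean fields of all orders were shown to satisfy Eq.\ (\ref{ins}). The reaction of the waves on the background has been obtained at its leading order $\epsilon^2$. Finally, we have not derived the four-wave collision term or the relaxation to local equilibrium that closes Landau's hydrodynamic equations. Both concern times beyond $\epsilon^{-2}$, which our expansion does not reach.

\end{document}
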